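\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Brownian motion of a heavy scatterer among many particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A convex body of large mass $M$ is enclosed in a dispersing billiard together with $N$ light particles, where $N$ may grow like a small power of $M$. For a free disk we prove the diffusion limit that Chernov and Dolgopyat obtained for $N=1$. For a body turning on a pivot we reach the longer time scale $M/N$, and show that the angular velocity converges to an Ornstein--Uhlenbeck process obeying the Einstein relation. The proof replaces the gas, for short periods, by independent billiards with a moving scatterer.
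\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
In Langevin's description, a heavy body in a gas feels a random force and a friction, and the temperature fixes the ratio of the two. Mechanical derivations of this description usually take the gas to be infinite or very dilute, so that almost every collision involves a particle which has not met the body before. In a closed container the opposite happens. The same particles return again and again, and each is affected, through the body, by all the others. Any loss of memory must then come from the instability of the dynamics.

Chernov and Dolgopyat \cite{CD} studied this situation for a heavy disk and \emph{one} light particle in a dispersing container. They proved a diffusion limit on the time scale $M^{2/3}$, where the random force is visible and friction is not. Among the open problems in Chapter~9 of their memoir are the extensions to several particles, to a number of particles growing with $M$, and to times long enough for the approach to equilibrium. These are the problems addressed here.

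\subsection{Main results and issues}
Theorem~\ref{thm:disk} gives the diffusion limit of the disk for any fixed number of particles, and for $N\to\infty$ with $N\le M^\alpha$. Like its predecessor, it follows the disk until it comes near the wall. This happens before friction has had time to act. In Theorem~\ref{thm:rotor} we therefore mount the body on a pivot, and follow it up to times of order $M/N$. The limit is the Langevin equation, with a friction coefficient given by a Green--Kubo formula in which all recollisions take part. The exponent $\alpha>0$ is small, and we have not tried to optimize it. Collisions of the disk with the wall are not treated.

Two issues arise that are absent from \cite{CD}. The first is that there are $N$ unstable directions, expanding at very different rates, and new singularities at simultaneous collisions. No growth lemma is at hand for such a system. We prove instead a shadowing lemma whose constants are polynomial in $N$, and control its exceptional set by Liouville's theorem. The second is that friction is as small as the error made in freezing the body, so it cannot be read from a comparison with a fixed table. Here the number of particles helps: a law of large numbers reduces the friction to an equilibrium average, which can be computed.

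\subsection{Relevant works}
Our treatment of a single gas particle follows the idea of Stenlund, Young and Zhang \cite{SYZ}, who studied a passive particle among slowly moving scatterers. Growth of unstable curves is proved for the moving table itself, while mixing is imported from frozen tables by a comparison over a limited time, with constants uniform over a compact family. We also use their uniform coupling estimate. In \cite{SYZ} the particle keeps its energy and does not act on the scatterers; both effects are essential below. For later work on time-dependent billiards see \cite{DL,DLsurvey}. Standard pairs with slow coordinates, and equidistribution estimates like Lemma~\ref{lem:local}, come from \cite{CD}.

The Ornstein--Uhlenbeck process was derived for a body in an infinite ideal gas in \cite{Holley,DGL1,DGL2,KL}, and in a rarefied gas of hard particles in \cite{BGS}. Wright \cite{Wright} treated a piston and finitely many particles in ergodic containers, on the time scale $M^{1/2}$ where the limit is deterministic. Friction and thermalization caused by a chaotic bath were predicted by Berry and Robbins \cite{BR} and Jarzynski \cite{Jar95}. Computing a response from the change of an equilibrium density is an old idea; see \cite{CELS,Jar97}.

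\subsection{About the exposition}
Section~\ref{sec:statements} states the results and reduces them to Theorem~\ref{thm:tech}. Sections~\ref{sec:geom} and~\ref{sec:one} contain the preliminaries. The only deep fact about billiards that we quote is Lemma~\ref{lem:frozen}. Section~\ref{sec:synopsis} outlines the proof of Theorem~\ref{thm:tech}, which is carried out in Sections~\ref{sec:ingredients} and~\ref{sec:proof}. The growth lemma is proved in the Appendix.

\section{Precise statement of main results}\label{sec:statements}

\subsection{Setup}
The container is the torus $\IT^2$ with finitely many fixed scatterers removed. These are disjoint and convex, with $C^\infty$ boundaries of positive curvature, and every straight line meets the interior of one of them. The heavy body is one of the following.
\begin{itemize}
\item A \emph{disk} with center $Q\in\IT^2$ and mass $M$.
\item A \emph{rotor}: a convex body with $C^\infty$ boundary of positive curvature, turned through the angle $Q\in\IR/2\pi\IZ$ about a fixed pivot, with moment of inertia $M$.
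\end{itemize}
We write $V=\dot Q$. The scatterers and the body are called \emph{obstacles}. Let $\Omega_\delta$ be the set of $Q$ for which the body is at distance $>\delta$ from the scatterers and from its own lattice translates. For the rotor we assume that $\Omega_\delta$ is the whole circle for some $\delta>0$.

Parametrize the boundary of each obstacle as $\gamma(r,Q)$, where $r$ is the angle of the outward unit normal $n$. Let $e=\rd n/\rd r$, let $\varrho=|\partial_r\gamma|$ be the radius of curvature, and put $g=n\cdot\partial_Q\gamma$. The normal velocity of the boundary is $g\cdot V$, and $g=0$ on the fixed scatterers.

There are $N$ point particles of unit mass, with states $z_i=(q_i,v_i)$ and energies $E_i=|v_i|^2/2$. They do not collide with each other. All motion is free between collisions, and collisions are elastic:
\begin{equation}\label{eq:collision}
v^+=v^-+jn,\qquad M(V^+-V^-)=J:=-jg,\qquad j=-\frac{2(v^-\cdot n-g\cdot V^-)}{1+|g|^2/M}.
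\end{equation}
We call $J$ the \emph{impulse}. The energy of the particle changes by $-J\cdot(V^++V^-)/2$. The flow is defined almost everywhere and preserves Lebesgue measure, as long as $Q\in\Omega_0$. The same holds for $M=\infty$, when $V$ is constant.

Given $Q$, let $\rd z=\rd q\,\rd v/(2\pi A)$, where $A$ is the free area, which does not depend on $Q$. The \emph{equilibrium law} of a particle at unit temperature is $e^{-E}\rd z$. Its expectation is denoted by $\langle\,\cdot\,\rangle$. \emph{We always assume that, given $(Q(0),V(0))$, the particles start independently with this law.} There is no other randomness.

Freezing the body at $Q$ gives a dispersing billiard. Let $F_Q$ be its collision map in the coordinates $(r,\vp)$, let $\mu_Q\propto\varrho\cos\vp\,\rd r\,\rd\vp$ be the invariant probability, and let $\bar\tau$ be the mean free path. At unit speed the impulse is $J_Q=-2g\cos\vp$. Since the area of the body is constant, $\mu_Q(J_Q)=0$. Define
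\[
\sigma^2(Q)=\frac1{\bar\tau}\sum_{n\in\IZ}\mu_Q\bigl(J_Q\otimes J_Q\circ F_Q^n\bigr).
\]
The terms are continuous in $Q$ by dominated convergence, and the series converges locally uniformly by Lemma~\ref{lem:frozen}. Thus $\sigma^2$ is continuous.

\subsection{Main results}
There are absolute constants $\alpha>0$ and $C_0$ for which the following hold. Convergence is in distribution as $M\to\infty$, uniformly on bounded intervals of $s$.

\begin{thm}\label{thm:disk}
Consider the disk, and assume that $\sigma^2$ is positive definite on $\Omega_0$. Let $N\le M^\alpha$ be constant or tend to infinity, and put $T=(M^2/N)^{1/3}$. Suppose $(Q(0),TV(0))$ has a fixed absolutely continuous law on $\Omega_0\times\IR^2$. Then, for all but countably many $\delta>0$, the process $(Q(Ts),TV(Ts))$ converges to the solution of
\[
\rd Q=U\,\rd s,\qquad \rd U=\sqrt{m_3}\;\sigma(Q)\,\rd\mathsf W,
\]
both being stopped when $Q$ leaves $\Omega_\delta$. Here $m_3=\langle|v|^3\rangle=3\sqrt{\pi/2}$ if $N\to\infty$, and $m_3=N^{-1}\sum_i|v_i(0)|^3$ if $N$ is constant. The Brownian motion $\mathsf W$ is independent of the initial data.
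\end{thm}

Nondegeneracy of $\sigma^2$ is used only for uniqueness of the limit. Note that our disk starts from a random state, whereas in \cite{CD} it starts at rest from a given point.

\begin{thm}\label{thm:rotor}
Consider the rotor, with $(\log M)^{C_0}\le N\le M^\alpha$. Suppose $(Q(0),\sqrt M\,V(0))$ has a fixed absolutely continuous law. Then $\sqrt M\,V(sM/N)$ converges to the Ornstein--Uhlenbeck process
\[
\rd U=-\Gamma U\,\rd s+\sqrt{2\Gamma}\,\rd\mathsf W,
\qquad
\Gamma=\frac{\langle|v|^3\rangle}{4\pi}\int_0^{2\pi}\sigma^2(Q)\,\rd Q .
\]
\end{thm}

The appearance of the same $\Gamma$ in both terms is the Einstein relation. When $\Gamma>0$, the limit relaxes to the Maxwellian law at the temperature of the gas. The angle turned, multiplied by $N/\sqrt M$, converges to $\int_0^sU$, which then diffuses with coefficient $1/\Gamma$.

By \cite[Section~7]{BSC}, $\sigma^2(Q)$ can vanish only if $J_Q$ sums to zero over every non-grazing periodic orbit. Applying this to the shortest segment from the rotor to the scatterers, one sees that $\Gamma>0$ whenever the length of that segment depends on $Q$.

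\subsection{Main technical result}
Call the settings of the two theorems Case~I and Case~II. In Case~II put $T=M/N$ and $m_3=\langle|v|^3\rangle$. In both cases let
\[
\nu=\sqrt{NT}/M,\qquad U=V/\nu,\qquad \lambda=M\nu^2=NT/M .
\]
Then $M^{-2/3}\le\nu\le M^{-1/2}$. In Case~I we have $\nu=1/T$ and $\lambda=(N^2/M)^{1/3}$, and in Case~II we have $\nu=M^{-1/2}$ and $\lambda=1$. We also set
\[
R=M^{3\alpha},\qquad \Delta=R^{4/3},\qquad L=2\lceil C_*\log M\rceil,
\]
where $C_*$ is large. Thus $N\le R^{1/3}$. Time is divided into windows of length $\Delta$, and $Q_k,V_k,U_k$ denote values at time $k\Delta$.

\begin{thm}\label{thm:tech}
Fix $\delta>0$ and $K>2$. Suppose the density of $(Q(0),U(0))$ is bounded by $K$ and supported in $\Omega_\delta\times\{|U|\le K-2\}$. There are a filtration $(\cF_k)$, a stopping time $k_*\le KT/\Delta+1$ and an adapted sequence $(Y_k)$ with the following properties.
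\begin{itemize}
\item[(i)] $\cF_k$ determines $Q_k$, $U_k$ and the initial speeds up to $o(1)$. With probability tending to one, either $k_*\Delta\ge KT$, or $|U_{k_*}|\ge K-1$, or $Q_{k_*}$ is within $o(1)$ of the complement of $\Omega_\delta$.
\item[(ii)] If $k<k_*$ and $k\Delta\le t\le(k+1)\Delta$, then $Q(t)\in\Omega_{\delta/2}$, $|U(t)|\le2K$, and $Y_k$ and $Y_{k+1}$ are within $M^{-1/4}$ of $U(t)$.
\item[(iii)] With $\max_k\IE\bigl[(|e_k|+|e_k'|)1_{k<k_*}\bigr]\to0$,
\begin{align*}
\IE[Y_{k+1}-Y_k\,|\,\cF_k]&=\tfrac\Delta T\bigl(-\tfrac12\lambda m_3\sigma^2(Q_k)U_k+e_k\bigr),\\
\IE[(Y_{k+1}-Y_k)^{\otimes2}\,|\,\cF_k]&=\tfrac\Delta T\bigl(m_3\sigma^2(Q_k)+e_k'\bigr).
\end{align*}
\item[(iv)] $\IP(k<k_*,\,|U_k|\le\eta)\le C\eta$ for all $k$ and $\eta>0$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorems~\ref{thm:disk} and~\ref{thm:rotor} assuming Theorem~\ref{thm:tech}]
Approximating in total variation, we may take the initial density as in Theorem~\ref{thm:tech}. By (ii) and (iii), the stopped process $Y_{\lfloor Ts/\Delta\rfloor\wedge k_*}$ has vanishing jumps, and its drift and quadratic characteristic grow at bounded rates up to $o(1)$. It is therefore tight, and each limit is a continuous semimartingale whose characteristics are the limits of the sums in (iii); see \cite[Chapters VI and IX]{JS}.

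In Case~I, $\lambda\to0$ and $\rd Q=U\,\rd s$. Thus each limit solves the equation of Theorem~\ref{thm:disk} until it is stopped. This equation has a unique solution in law, since its diffusion matrix in the $U$ variables is continuous and positive definite \cite{Priola}. We apply this with $\delta/2$ in place of $\delta$ and let $K\to\infty$. The exit time from $\Omega_\delta$ is almost surely continuous at the limit path for all but countably many $\delta$. This proves Theorem~\ref{thm:disk}.

In Case~II, $\rd Q=\varpi U\,\rd s$ with $\varpi=\sqrt M/N\to\infty$. Let $\bar\sigma^2$ be the mean of $\sigma^2$ over the circle. Suppose $|U|\ge\eta$ on an interval of length $l$, and $U$ oscillates there by at most $\eta^2$. Changing variables from $s$ to $Q$ gives
\[
\int(\sigma^2(Q)-\bar\sigma^2)\,\rd s=O\bigl(\eta l+(\eta\varpi)^{-1}\bigr),
\]
and the same holds with a factor $U$ inserted. By tightness the oscillation condition holds on all intervals of length $l$, with probability close to one, if $l$ is small. By (iv), the intervals on which $|U|$ falls below $\eta$ have expected total length $O(\eta)$. Hence $\sigma^2(Q)$ may be replaced by $\bar\sigma^2$ in the limiting characteristics. Letting $K\to\infty$ proves Theorem~\ref{thm:rotor}.
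\end{proof}

\noindent{\bf Standing hypothesis.} From now on $\delta$ and $K$ are fixed, the body lies in $\Omega_{\delta/2}$, and $M$ is large. Constants $C,c>0$ and $\vartheta\in(0,1)$ may depend on $\delta$, $K$ and the obstacles. An \emph{exponent} $C$ is always absolute. We take $\alpha$ so small that each of the finitely many factors $R^C$ below is at most $M^{1/100}$.

\section{Preliminaries I: Geometry of orbits}\label{sec:geom}

In this section $R$ can be any large number. We consider an orbit on $[0,t']$, where $0\le t<t'\le t+R^2$. We assume that $N\le R$, that all speeds lie in $[1/R,R]$, and that $|V|+1/M\le\ve$. The value $M=\infty$ is allowed. Each particle has at least one collision, and no collisions are grazing or simultaneous.

\subsection{Shadowing}
Lift the orbit to the plane, and number all collisions chronologically by $a=1,2,\dots$. Let $a^-$ be the previous collision of the particle involved in $a$. Put $X_a=(r_a,t_a,Q_a,v_a,V_a)$, where the velocities are outgoing, and $q_a=\gamma(r_a,Q_a)$. The orbit solves
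\begin{equation}\label{eq:orbit}
\begin{aligned}
Q_a&=Q_{a-1}+(t_a-t_{a-1})V_{a-1},\\
q_a&=q_{a^-}+(t_a-t_{a^-})v_{a^-},\\
(v_a,V_a)&=\mathcal R(r_a,Q_a,v_{a^-},V_{a-1}),
\end{aligned}
\end{equation}
where $\mathcal R$ is the rule \eqref{eq:collision}. Each equation involves boundedly many variables, and its first two derivatives are bounded by $R^C$, \emph{also near grazing}.

The initial data depend on a parameter $x\in\IR^N$ in one of two ways.
\begin{itemize}
\item[(A)] Particle $i$ is regarded as emitted at time $-1/|v_i|$ from its \emph{source} $q_i-v_i/|v_i|$. The sources, the speeds, $Q(0)$ and $V(0)$ are fixed, and $x$ is the list of directions.
\item[(B)] $N=1$, $t=0$, and the particle leaves an obstacle at time $0$ from the point $r_0=x$. Its direction $\theta_0$, its speed and $Q(0)$ are functions of $x$ with bounded $C^2$ norms. The derivative of $\theta_0$ is at least $1$, and the derivatives of the other two are $O(\ve)$.
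\end{itemize}
Write \eqref{eq:orbit} as $\cE(x,X)=0$. The $N$ coordinates $r_a$ belonging to the last collision of each particle are called \emph{final}. Let $\beta_a$ be the absolute value of the normal relative velocity at collision $a$, and define weights
\[
\omega_a=\exp\bigl(-c\,(t-t_a)^+/R\bigr)
\]
with $c$ small.

\begin{lem}[Shadowing]\label{lem:shadow}
Let $\widetilde\cE$ be obtained from $\cE$ by changing each equation with $t_a>t$, as a function of the variables of the collisions $a$, $a-1$ and $a^-$, by at most $\zeta$ in $C^1$. If $\ve,\zeta\le R^{-C}$, then $\widetilde\cE=0$ has a solution $(\tilde x,\widetilde X)$ with the same final coordinates and
\[
|\widetilde X_a-X_a|\le R^C\zeta\omega_a,\qquad|\tilde x-x|\le R^C\zeta\omega_1 .
\]
For either system, the solution with these final coordinates is unique within weighted distance $R^{-C}$. The map $x\mapsto\tilde x$ is locally $C^1$, and
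\begin{equation}\label{eq:jac}
\Bigl|\log\bigl|\det\partial\tilde x/\partial x\bigr|\Bigr|\le R^C\zeta\sum_a\omega_a/\beta_a
\end{equation}
whenever the right side is at most one.
\end{lem}

\begin{proof}
Use the norm $\|X\|=\max_a|X_a|/\omega_a$, giving $x$ the weight $\omega_1$. A flight lasts at most $CR$, so the weights of $a^-$, $a-1$ and $a$ have ratios close to one. There are at most $R^C$ collisions per unit time, so
\begin{equation}\label{eq:sum}
\sum_{b\le a}\omega_b\le R^C\omega_a .
\end{equation}
Let $\cM$ be the derivative of $\cE$ in all variables except the final ones. We claim that $\|\cM^{-1}\|\le R^C$.

Let $\cM(\delta x,\delta X)=f$, and put $\Xi=\ve\|(\delta x,\delta X)\|+\|f\|$. We sum the linearized equations forward in time, using \eqref{eq:sum}. The increments of $V$ carry a factor $1/M$, so $\|\delta V\|\le R^C\Xi$. The increments of $Q$ and of the speeds vanish when $V=0$ and $M=\infty$. Hence $\|\delta Q\|$ and the norm of the variation of the speeds are also at most $R^C\Xi$.

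Now fix a particle and number its own collisions by $n$. Let $\theta_n$ and $\tau_n$ be the direction and length of the flight following collision $n$. Put $c_n=\varrho_n\cos\vp_n\ge0$, where $\vp_n$ is the angle of reflection relative to the moving boundary. The component of the second equation in \eqref{eq:orbit} normal to the flight, and the reflection law, give
\[
\tau_n\,\delta\theta_n=-c_n\,\delta r_n-c_{n+1}\,\delta r_{n+1},\qquad
\delta\theta_{n-1}+\delta\theta_n=2\,\delta r_n ,
\]
up to errors of norm $R^C\Xi$. With such errors, therefore,
\begin{equation}\label{eq:tri}
\frac{c_{n-1}}{\tau_{n-1}}\,\delta r_{n-1}+\Bigl(2+\frac{c_n}{\tau_{n-1}}+\frac{c_n}{\tau_n}\Bigr)\delta r_n+\frac{c_{n+1}}{\tau_n}\,\delta r_{n+1}=0 .
\end{equation}
The last $\delta r_n$ is zero. In case (A) we have $c_0=0$ and $\tau_0\ge1$. In case (B) there is one more row, $(\rd\theta_0/\rd x+c_0/\tau_0)\,\delta r_0+(c_1/\tau_0)\,\delta r_1=0$.

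The entries of this tridiagonal matrix are bounded. In each \emph{column} the diagonal entry exceeds the sum of the others by at least one. By the Neumann series, the $(m,n)$ entry of the inverse is $O(\vartheta^{|m-n|})$. For small $c$ the inverse is thus bounded in the weighted norm, and $\|\delta r\|+\|\delta\theta\|\le R^C\Xi$. Summing the tangential components of the flight equations then gives $\|\delta t\|\le R^C\Xi$. Altogether $\|(\delta x,\delta X)\|\le R^C\Xi$, and the term containing $\ve$ can be absorbed. This proves the claim.

Existence, uniqueness and the distance bound follow by applying the contraction principle to $\mathrm{id}-\cM^{-1}\widetilde\cE$ and $\mathrm{id}-\cM^{-1}\cE$.

For the Jacobian, observe that $\partial\cE/\partial X$ is block triangular in chronological order. The determinant $\mathfrak d_a$ of block $a$ is, up to sign, $\partial_r\gamma\times(v_{a^-}-\partial_Q\gamma\,V_{a-1})$. So $|\mathfrak d_a|=\varrho_a\beta_a$. By Cramer's rule,
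\[
\bigl|\det\partial r_{\rm final}/\partial x\bigr|=|\det\cM|\Big/\prod_a|\mathfrak d_a| ,
\]
an identity of the type of Hill's formula \cite{BT}. The same identity holds for $\widetilde\cE$. The rows of block $a$ in the two systems, evaluated at their respective solutions, differ by $R^C\zeta\omega_a$. Hence $|\tilde{\mathfrak d}_a/\mathfrak d_a-1|\le R^C\zeta\omega_a/\beta_a$. Conjugation by the weights does not change determinants. After it, the inverses of the matrices on the segment from $\cM$ to $\widetilde\cM$ have entries at most $R^C$. Integrating $\rd\log\det\cM=\operatorname{tr}(\cM^{-1}\rd\cM)$ along this segment gives $|\log(\det\widetilde\cM/\det\cM)|\le R^C\zeta\sum_a\omega_a$. Since $\beta_a\le2R$, this proves \eqref{eq:jac}.
\end{proof}

\subsection{Regular orbits}
A solution of \eqref{eq:orbit} may pass through an obstacle, and we need a condition excluding this. Let $d_\iota$ range over the distances from a particle to an obstacle. Let $S_\eta$ be the set of states where two of the $d_\iota$ are at most $\eta$, or where $d_\iota\le\eta$ and $|\dot d_\iota|\le\eta$ for some $\iota$. An orbit is \emph{$\eta$-regular} on an interval if it avoids $S_\eta$ there, and all $d_\iota$ exceed $\eta$ at the endpoints.

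A measure on states is \emph{dominated} if it is at most $C$ times a probability under which, given $(Q,V)$, the particles are independent with the equilibrium law.

\begin{lem}\label{lem:regular}
{\rm(a)} Suppose an orbit is $\eta$-regular on an interval. Consider a piecewise free motion whose collision data for that interval are within $\eta R^{-C}$ of those of the orbit. Then no particle meets an obstacle except at the listed collisions, and these occur in the same order.

{\rm(b)} Suppose a measure on orbits is dominated at each time of an interval of length $l\ge1$, and for one more unit of time. Then the orbits which are not $\eta$-regular there have measure at most $R^Cl\eta$. The integral of $\sum_a1/\beta_a$, summed over the interval, is at most $CNl$.
\end{lem}

\begin{proof}
(a) Contact is possible only during a maximal interval on which some $d_\iota\le\eta$ for the given orbit. On it all other distances exceed $\eta$, so neither motion has any other listed collision. Since $|\dot d_\iota|>\eta$, the function $d_\iota$ decreases to zero and then increases. For the nearby motion, the derivatives before and after its listed collision are within $\eta/2$ of such values. They therefore have the same signs.

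(b) An orbit which meets $S_\eta$ spends time at least $\eta R^{-C}$ in $S_{4\eta}$. Indeed, $d_\iota$ and $|\dot d_\iota|$ change at rate at most $R^C$, unless a different collision intervenes, and in that case two distances are small. A dominated measure gives $S_{4\eta}$ mass at most $CN^2\eta^2$. The first claim follows by Fubini's theorem, the endpoints contributing $CN\eta$. The second holds because the flux of Lebesgue measure through a collision surface carries the factor $\beta_a$.
\end{proof}

\section{Preliminaries II: One particle and a moving scatterer}\label{sec:one}

Here $N=1$, the speed is close to one, and the body moves with a prescribed constant velocity $V$. We assume $|V|\le\ve$, where $M^{-1}\le\ve\le M^{-2/5}$, and follow at most $CR^2$ collisions.

\subsection{Growth of unstable curves}
At a collision write
\[
v^\pm=(g\cdot V)\,n+w(\pm\cos\vp\;n+\sin\vp\;e),\qquad y=(Q,w).
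\]
The collision map $F$ acts on $(r,\vp,y)$, and changes $y$ by $O(\ve)$. Grazing means exactly $\vp=\pm\pi/2$. The \emph{label} of a flight is the pair of lifted obstacles that it joins. As in \cite{CM}, homogeneity strips are cut out by the lines $\pi/2-|\vp|=k^{-2}$, $k\ge k_0$.

A \emph{standard curve} $W$ is a graph $r\mapsto(\vp(r),y(r))$ in one strip. With dots denoting $r$-derivatives and $\xi=\dot\vp$, we require
\[
\tfrac12\le\xi\le K_0,\quad |\dot y|\le K_1\ve(1+\xi),\quad |\dot\xi|+K_2|\ddot y|\le K_3(1+\xi)^2,\quad |W|:=\int(1+\xi)\,\rd r\le\delta_0 .
\]
A \emph{standard pair} is such a curve with a probability $\rho\,\rd r$ satisfying $|\dot\rho/\rho|\le K_4(1+\xi)|W|^{-2/3}$. A \emph{standard family} is a mixture of pairs, and $\cZ$ denotes the average of $1/|W|$ over it.

\begin{lem}[Growth lemma]\label{lem:growth}
The constants can be chosen so that the following hold. The image under $F^n$ of a standard family is a standard family, and
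\[
\cZ_n\le\vartheta^n\cZ_0+C .
\]
Its curves contract by a factor $\vartheta$ at each backward step. The label of the next flight is locally constant off a finite union $\cS$ of smooth hypersurfaces. These include $\vp=\pm\pi/2$, and are uniformly transversal to standard curves.
\end{lem}

The proof is in the Appendix. In any standard family, the points within $\eta$ of $\cS$ or of the ends of their curve have probability at most $C\eta\cZ$. Also $\IE[1/\cos\vp]\le C\cZ$, since $|W|\le C\cos\vp$. We write $\cG_n$ for the partition into preimages of the curves present at step $n$.

\subsection{Frozen tables}
A \emph{test function} is a function $H$ of finitely many consecutive collisions and their labels. Its norm $\|H\|$ is its supremum plus its Lipschitz constant, in the maximum distance, among sequences with equal labels.

\begin{lem}[Uniform mixing]\label{lem:frozen}
Uniformly in $Q\in\Omega_{\delta/2}$, every standard pair of the frozen table and every test function satisfy
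\[
\bigl|\IE[H\circ F_Q^n]-\mu_Q(H)\bigr|\le C\|H\|\vartheta^n/|W| .
\]
Moreover $|\mu_Q(J_Q\otimes J_Q\circ F_Q^n)|\le C\vartheta^{|n|}$.
\end{lem}

This is the usual consequence of the coupling lemma \cite[Chapter~7]{CM}. That lemma couples a family with bounded $\cZ$ to $\mu_Q$ so that, outside probability $C\vartheta^n$, the two points lie on one local stable manifold after $n$ steps. Its constants are uniform over compact families of tables by \cite[Sections~5--8]{SYZ}; see also \cite[Appendix~A]{CD}. Our pairs meet the regularity conditions of these references after a bounded number of steps.

Fix $C_*$ so that $\vartheta^{L/2}\le M^{-300}$ for the rates in Lemmas~\ref{lem:growth} and~\ref{lem:frozen}.

\subsection{Local equilibrium}
For $y_0=(Q_0,w_0)$, let $\mu_{y_0}(H)$ be the mean of $H$ in the table frozen at $Q_0$, at speed $w_0$.

\begin{lem}\label{lem:local}
Consider a standard pair with $|W|\ge M^{-200}$ on which $|y-y_0|\le\zeta$, where $\zeta\ge\ve$. If $H$ depends on at most $3L$ collisions, then
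\[
\bigl|\IE[H\circ F^L]-\mu_{y_0}(H)\bigr|\le L^C\zeta\|H\| .
\]
\end{lem}

\begin{proof}
We may assume $\zeta\le L^{-C}$. After $L/2$ steps we have a family with $\cZ\le C$ and $|y-y_0|\le CL\zeta$. Take one of its pairs $(W',\rho)$. Replacing $y$ by $y_0$ and $V$ by $0$ gives a standard pair of the frozen table. We compare the next $4L$ collisions by Lemma~\ref{lem:shadow}, in case (B), with $L$ in the role of $R$.

Discard the points which start within $L^C\zeta$ of the ends of $W'$, or come within $L^C\zeta$ of $\cS$. By Lemma~\ref{lem:growth} they have probability at most $L^C\zeta/|W'|$. For the others the shadow is a true frozen orbit. Indeed, by induction each of its flights has the right label, and arrives with $\cos\vp>0$, hence at the point of entry. By local uniqueness the map $x\mapsto\tilde x$ is injective on these points.

We have $\rho(\tilde x)/\rho(x)=1+O(L^C\zeta/|W'|)$. The right side of \eqref{eq:jac} has mean at most $L^C\zeta/|W'|$. So the two pairs can be coupled, outside probability $L^C\zeta/|W'|$, with equal labels and orbits within $L^C\zeta$. Apply Lemma~\ref{lem:frozen} with $n=L/2$, and average over $W'$.
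\end{proof}

\section{Theorem~\ref{thm:tech}: synopsis of proof}\label{sec:synopsis}

\noindent{\bf A. A priori information.} Conservation of energy and of phase volume keeps the law of the system dominated. This controls events at a single time, but gives no independence between past and future.

\medskip
\noindent{\bf B. Decoupling.} At the start of a window we switch off the recoil of the body, and give each particle a tiny independent kick. This changes the equations \eqref{eq:orbit} by $R^C/M$. By Lemma~\ref{lem:shadow}, the change is undone by a nearly measure-preserving change of the initial directions, whose effect decays into the past. Conditionally on a coarse record of the past, we may therefore treat the particles as independent billiards with a moving scatterer.

\medskip
\noindent{\bf C. Delayed impulses.} Mixing is known to us in terms of collisions, and a particle needs $O(L)$ of them to forget its state. We therefore credit each impulse to the time of the collision that occurred $2L$ steps earlier. This changes the momentum of the body by a small coboundary, as in Gordin's method \cite{Gordin}.

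\medskip
\noindent{\bf D. Friction.} The conditional mean of the delayed impulses has the size of the friction, up to logarithms. In Case~I this is negligible. In Case~II we do not compute it for an individual particle. It is the same function of the state for every particle, so by A its sum over the particles is close to $N$ times its equilibrium mean. That mean is found from Liouville's theorem.

\section{Main ingredients in the proof of Theorem~\ref{thm:tech}}\label{sec:ingredients}

\subsection{The record and the stopping time}
At each time $k\Delta$ record the coordinates of $(Q,MV,|v_1|,\dots,|v_N|)$, rounded to a grid of mesh $M^{-1/10}$. The grid is shifted by an independent uniform variable. Let $\cF_k$ be generated by the shift and by the records up to index $k$. Let $k_*$ be the first $k$ such that $k\Delta\ge KT$, or such that the record shows $Q\notin\Omega_\delta$, or $|U|>K$, or a speed outside $[3/R,L/4]$.

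Let $k<k_*$. During $[k\Delta,(k+3)\Delta]$ each particle has at most $CL\Delta$ collisions. Each of them changes its speed by $O(\nu)$ and changes $V$ by $O(L/M)$. On this interval, therefore,
\begin{equation}\label{eq:window}
|V-V_k|\le CNL^2\Delta/M,\qquad |U|\le2K,\qquad Q\in\Omega_{\delta/2},\qquad 2/R\le|v_i|\le L/2 .
\end{equation}

\begin{lem}\label{lem:dominated}
Restricted to $\{k<k_*\}$, the law of the state at any time $t\le(k+3)\Delta$ is dominated.
\end{lem}

\begin{proof}
The density with respect to $\rd Q\,\rd U\prod_i\rd z_i$ is constant along orbits, so it is at most $K\exp(-\sum_iE_i(0))$. The energy $\sum_iE_i+\lambda|U|^2/2$ is conserved, and $\lambda\le1$. Hence the density is at most $Ke^{K^2/2}\exp(-\sum_iE_i(t))$. By \eqref{eq:window}, $(Q,U)$ lies in a fixed bounded set.
\end{proof}

\subsection{Decoupling}
A \emph{kick} rotates a particle, together with its velocity, about its source. The angle is uniform on $[-M^{-100},M^{-100}]$. Each such rotation preserves the speed and $\rd q\,\rd v$.

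Fix $k$ and put $t=k\Delta$. The \emph{decoupled process} follows the true dynamics until time $t$. Then the particles receive independent kicks, and the motion continues with $M=\infty$. Given the state $Z_t$ before the kicks, the particles are independent. If a kick puts a particle inside an obstacle, we set its later impulses to zero.

Let $H$ be a function of the initial speeds, of $(Q,MV,|v_1|,\dots,|v_N|)$ at time $t$, and of the times and impulses of the collisions in the next two windows. Assume that $H$ is bounded by $R^{10}$. Assume also that it is $R^{10}$-Lipschitz when the number of collisions of each particle in each window is fixed. Let $H^{\rm dec}(Z_t)$ be its conditional mean in the decoupled process, the initial speeds being kept as parameters.

\begin{prop}\label{prop:decouple}
$\IE\Bigl[1_{k<k_*}\bigl|\IE[H-H^{\rm dec}(Z_t)\,|\,\cF_k]\bigr|\Bigr]\le M^{-3/4}$.
\end{prop}

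\begin{proof}
Consider true orbits with $k<k_*$. Call one \emph{regular} if it is $M^{-10}$-regular on $[0,t-\Delta]$ and $M^{-9/10}$-regular on each window in $[t-\Delta,t+2\Delta]$, negative times being omitted. By Lemmas~\ref{lem:regular}(b) and~\ref{lem:dominated}, the other orbits have probability at most $R^CM^{-9/10}$.

Fix the kick angles, the initial sources and speeds, and $(Q(0),V(0))$. The initial law is then a constant multiple of Lebesgue measure in the directions $x$, on the set where all particles are outside the obstacles. The equations of the decoupled process differ from \eqref{eq:orbit} only for $t_a>t$, and by at most $\zeta=R^C/M$ in $C^1$. Indeed, $1/M$ is replaced by $0$, and the flights in progress at time $t$ are bent by the kicks.

Lemma~\ref{lem:shadow}, in case (A), assigns to a regular orbit a solution of these equations. Before time $t-\Delta$ the weights are at most $\exp(-cR^{1/3})$. So Lemma~\ref{lem:regular}(a) applies on all our intervals. It shows that the solution is the decoupled orbit of $\tilde x$, with the same collisions in the same order and in the same windows. Two regular orbits with the same $\tilde x$ thus solve the same equations, have the same final coordinates, and are within $R^C/M$ in the weighted norm. They coincide, so $x\mapsto\tilde x$ is injective.

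Consequently the measure $\min(1,|\det\partial\tilde x/\partial x|)\,\rd x$ on regular orbits has image at most $\rd\tilde x$. This defines a partial coupling of the two processes. By \eqref{eq:jac} and Lemma~\ref{lem:regular}(b), the mass lost through the Jacobian is at most $R^C/M$.

For coupled orbits, consider the recorded quantities at a time $j\Delta\le t$. The values of $Q$ differ by $R^CM^{-1}e^{-c(t-j\Delta)/R}$. So do the speeds and the values of $MV$, the latter being sums of impulses, unless a collision is moved across $j\Delta$. For $j<k-1$ this requires some $d_\iota\le M^{-10}$ at that time, an event of negligible total probability; for $j\ge k-1$ it is excluded by regularity. Averaging over the shift of the grid, the records differ with probability at most $R^CM^{-9/10}$.

The event $\{k<k_*\}$ has the same probability for both processes. Their restrictions to it are therefore coupled up to mass $R^CM^{-9/10}$, with equal records and with values of $H$ within $R^C/M$. Testing against an arbitrary $\cF_k$-measurable function bounded by one gives the claim.
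\end{proof}

\subsection{Moments for one particle}
Let the body start from $Q$ with constant velocity $V$, where $|V|\le2K\nu$. Let $P$ be the total impulse that a particle delivers during $(0,\Delta]$. For a time $u$, let $t_n$ and $J_n$, $n\ge1$, be the times and impulses of its collisions after $u$, including those with fixed scatterers. Set
\[
D(u)=\sum_{n\le2L}J_n+\sum_{n\ge1}\bigl(1-(t_n-u)\bigr)^+J_{n+2L}.
\]
For speeds in $[1/R,L]$ we have $|D(u)|\le CL|v|$. Numbering from time $0$, the \emph{delayed impulse} is
\begin{equation}\label{eq:B}
B:=P+D(\Delta)-D(0)=\sum_{n\ge1}\chi(t_n)J_{n+2L},\qquad\chi(t)=\min\bigl(t,\,1,\,(\Delta+1-t)^+\bigr).
\end{equation}
For the true system we define $P_i$, $D_i$ and $B_i$ in the same way in each window.

Call a state $z$ \emph{good} if its speed is in $[1/R,L]$, it is at distance $>M^{-10}$ from the obstacles, and its orbit avoids $S_{M^{-10}}$ up to and including its first collision. By Lemma~\ref{lem:regular}(b), the states with such a speed which are not good have equilibrium probability at most $M^{-9}$. They will be ignored below, since all our functionals are bounded by $R^C$. Write $\IE_z$ for the expectation after a kick applied to $z$.

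\begin{lem}\label{lem:moments}
For good $z=(q,v)$,
\[
|\IE_zB|\le L^C\Delta|v|\nu,\qquad|\IE_zP|\le L^C,\qquad
\IE_zP^{\otimes2}=\Delta|v|^3\sigma^2(Q)+O(L^C\sqrt\Delta).
\]
\end{lem}

\begin{proof}
Rescale time so that the speed is one. The window then has length $\Delta'=\Delta|v|\in[R^{1/3},R^2]$, and Section~\ref{sec:one} applies with $\ve=2K\nu/|v|$. All kicked states have their first collision on the same obstacle. They form there a standard family with $\cZ\le CM^{100}$; see the end of the Appendix. At each later step, curves shorter than $M^{-200}$ have probability $O(M^{-100})$, and can be neglected.

On an atom of $\cG_{n+L}$, the data of the first $n$ collisions are constant up to $M^{-200}$, by backward contraction. Lemma~\ref{lem:local}, with $y_0$ on that atom's curve, gives $\IE[J_{n+2L}|\cG_{n+L}]=O(L^C\ve)$. There are $O(\Delta')$ terms in \eqref{eq:B}. Undoing the scaling gives the first bound, and the second follows from it and \eqref{eq:B}.

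For the third, it suffices to consider the component of $J$ in a fixed direction. Let $\Sigma_n=J_1+\dots+J_n$. Let $n_*$ be the first $n$ such that $t_n\ge\Delta'$ somewhere on the atom of $\cG_n$. As $t_n$ varies by $O(1)$ on such an atom, $t_{n_*}=\Delta'+O(1)$. Write
\[
\Sigma_{n+3L}^2-\Sigma_{n+3L-1}^2=\Bigl(J_{n+3L}^2+2J_{n+3L}\sum_{m=n+L}^{n+3L-1}J_m\Bigr)+2J_{n+3L}\Sigma_{n+L-1}.
\]
Apply Lemma~\ref{lem:local} with $y_0=(Q,1)$ and $\zeta=CR^2\ve$. The bracket has conditional mean $\bar\tau\sigma^2(Q)+O(R^C\ve)$ given $\cG_n$. The last term has conditional mean $O(R^C\ve)$ given $\cG_{n+2L}$. Summing over $n<n_*$ yields
\[
\IE\,\Sigma_{n_*+3L-1}^2=\bar\tau\sigma^2(Q)\,\IE n_*+O(L^2).
\]
The same argument for the flight times gives $\bar\tau\,\IE n_*=\Delta'+O(L)$. Since $P=\Sigma_{n_*+3L-1}+O(L)$, we obtain $\IE P^2=\Delta'\sigma^2(Q)+O(L\sqrt{\Delta'}+L^2)$. It remains to undo the scaling.
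\end{proof}

\subsection{The friction}
In this subsection we are in Case~II, so that $V$ is a scalar. Let $\psi(E)\in[0,1]$ be a smooth cutoff, equal to one for speeds in $[2/R,L/2]$ and supported on speeds in $[1/R,L]$. Put $f=\psi e^{-E}$. We choose $\psi$ with $\int|f'|\,\rd z\le C$ and $|f''|\le R^C$. Define
\[
\bar D(Q,V)=\langle\psi D(0)\rangle=O(L^2).
\]

\begin{lem}\label{lem:friction}
Uniformly in $Q$ and $|V|\le2K\nu$,
\[
\langle\psi\,\IE_zB\rangle=-\tfrac12m_3\sigma^2(Q)\,\Delta V+\bar D(Q+\Delta V,V)-\bar D(Q,V)+o(\Delta\nu).
\]
Moreover, a change of $(Q,V)$ by $R^C/M$ changes $\bar D$ by at most $M^{-3/4}$.
\end{lem}

\begin{proof}
The kick changes $\rd z$ only within $M^{-100}$ of the obstacles. It can thus be inserted or removed in the integrals below.

Let $G(E)=\int_E^\infty f$. The flow preserves $\rd z$ and the free area is constant, so
\[
\int\bigl[G(E(\Delta))-G(E(0))\bigr]\,\rd z=0 .
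\]
Here $E(\Delta)=E(0)-VP$. Expand to second order and divide by $V$; the value $V=0$ follows by continuity. This gives
\[
\int fP\,\rd z=\tfrac12V\int f'P^2\,\rd z+O(R^C\nu^2).
\]
Now $\int f'|v|^3\,\rd z=-m_3+o(1)$. By Lemma~\ref{lem:moments}, the right side is $-\frac12m_3\sigma^2(Q)\Delta V+o(\Delta\nu)$.

Next, invariance of $\rd z$ gives $\int f(E(\Delta))D(\Delta)\,\rd z=\bar D(Q+\Delta V,V)$. Replacing $E(\Delta)$ by $E(0)$ in this integral costs at most
\[
L^C\nu\int|f'|\,|P|\,\rd z+R^C\nu^2\le L^C\nu\sqrt\Delta=o(\Delta\nu).
\]
With \eqref{eq:B}, this proves the formula.

For the last assertion, use the partial coupling from the proof of Proposition~\ref{prop:decouple}, with one particle and $t=0$. Both systems now have $M=\infty$, and their equations differ only through the initial state of the body. The measure $f\,\rd z$ stays dominated, because the energy changes by $o(1)$. Its total mass is the same for both systems. The uncoupled mass is at most $R^CM^{-9/10}$, and coupled values of $D(0)$ differ by $R^C/M$.
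\end{proof}

\subsection{Control of the speeds}
Slow particles mix slowly, so we must show that they do not appear.

\begin{lem}\label{lem:speeds}
The probability that the record at $k_*$ shows a speed outside $[3/R,L/4]$ tends to zero. Moreover,
\[
\max_k\IE\Bigl[1_{k<k_*}\Bigl|N^{-1}\sum_i|v_i(k\Delta)|^3-m_3\Bigr|\Bigr]\to0 .
\]
\end{lem}

\begin{proof}
Fix a particle, and let $E_k$ be its energy at time $k\Delta$. Let $1/R\le b\le L$. Let $h(E)$ be constant for speeds above $b$, with $|h'|\le Cb^{-2}$ and $|h''|\le Cb^{-4}$. We allow $h'$ to depend on $E_0$, with Lipschitz constant $Cb^{-4}$. We claim that, for every $n$,
\begin{equation}\label{eq:speed}
\bigl|\IE[h(E_{n\wedge k_*})-h(E_0)]\bigr|\le L^C\lambda b^2\Delta+CM^{-1/4}.
\end{equation}

A window $k<k_*$ contributes only if the speed is at most $2b$. By Lemma~\ref{lem:dominated} this has probability $O(b^2)$. In that event the absolute values of the impulses add up to $O(\Delta b^2)$. By \eqref{eq:window} and $\nu^2\le1/M$,
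\[
h(E_{k+1})-h(E_k)=-A_k\cdot P+O(L^CN\Delta^2/M),\qquad A_k=h'(E_k)V_k .
\]
There are $O(T/\Delta)$ windows and $NT/M=\lambda$. So these errors have the size allowed in \eqref{eq:speed}.

Substitute $P=B-D((k+1)\Delta)+D(k\Delta)$. By Proposition~\ref{prop:decouple}, applied to $A_k\cdot B/\nu$, and by Lemma~\ref{lem:moments},
\[
|\IE[1_{k<k_*}A_k\cdot B]|\le L^C\Delta b\nu^2+\nu M^{-3/4}.
\]
These bounds add up to at most $L^C\lambda b+CM^{-1/4}$. We sum the terms with $D$ by parts. Since $|A_{k+1}-A_k|\le L^Cb^{-2}N\Delta/M$ and $|D|\le CLb$, they contribute $L^C\lambda b$, plus boundary terms $O(R^C\nu)$. As $b\Delta\ge1$, this proves \eqref{eq:speed}.

Take $b=5/R$, and let $h\ge0$ equal one for speeds below $4/R$ and zero above $b$. Summing \eqref{eq:speed} over the particles bounds the probability of a slow particle at $k_*$ by
\[
CNR^{-2}+L^CN\Delta R^{-2}+CNM^{-1/4}\to0 .
\]
A fast particle at $k_*$ has probability at most $CTNe^{-cL^2}\to0$, by Lemma~\ref{lem:dominated}.

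If $N\to\infty$, the last assertion follows from Lemma~\ref{lem:dominated} and the law of large numbers. If $N$ is constant, then $\lambda=O(M^{-1/3})$. Take $b=L$ and $h=L^{-4}(E-E_0)^2$, cut off smoothly between the speeds $L/2$ and $L$. Then \eqref{eq:speed} shows that the energies change by a negative power of $M$ in mean square, which suffices.
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:proof}

Property (i) follows from the definition of the record and Lemma~\ref{lem:speeds}. Property (iv) follows from Lemma~\ref{lem:dominated}.

Put $\Pi=M\nu=\sqrt{NT}$, and set $\bar D=0$ in Case~I. On the event $\{k_*>0,\ k\le k_*\}$ define
\[
Y_k=\Pi^{-1}\,\IE\Bigl[MV_k+\sum_iD_i(k\Delta)-N\bar D(Q_k,V_k)\,\Big|\,\cF_k\Bigr].
\]
The record determines $MV_k$ to within one, so
\begin{equation}\label{eq:Y}
\Pi Y_k=MV_k+O(NL^C).
\end{equation}
Since $\Pi\ge M^{1/3}$, this and \eqref{eq:window} give (ii).

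It remains to prove (iii). All errors below are measured in $L^1$ on $\{k<k_*\}$, uniformly in $k$. We write $z_i$ for the state of particle $i$ at time $k\Delta$.

\subsection{The drift}
By \eqref{eq:B},
\[
\Pi\,\IE[Y_{k+1}-Y_k|\cF_k]=\IE\Bigl[\sum_iB_i-N\bar D(Q_{k+1},V_{k+1})+N\bar D(Q_k,V_k)\,\Big|\,\cF_k\Bigr].
\]
We need this up to $o(\Pi\Delta/T)$, and
\[
\Pi\Delta/T=N\Delta\nu/\lambda\ge NM^{-2/3}.
\]
Errors of size $NM^{-3/4}$ are therefore harmless. In particular, Proposition~\ref{prop:decouple} lets us replace each $B_i$ by $\IE_{z_i}B$.

In Case~I, Lemma~\ref{lem:moments} bounds the result by $L^CN\Delta\nu$. This is $o(\Pi\Delta/T)$ because $\lambda L^C\to0$. The drift term displayed in (iii) also tends to zero.

In Case~II put $\Psi(z)=\psi\,\IE_zB$ for good $z$, and $\Psi=0$ otherwise. This function depends on $(Q_k,V_k)$ but not on the other particles, and $|\Psi|\le L^C\Delta\nu$. By \eqref{eq:window}, $\psi=1$ at every $z_i$. Lemma~\ref{lem:dominated} and the variance of an independent sum give
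\[
\IE\Bigl[1_{k<k_*}\Bigl|\sum_i\Psi(z_i)-N\langle\Psi\rangle\Bigr|\Bigr]\le\sqrt N\,L^C\Delta\nu=o(N\Delta\nu),
\]
provided $C_0$ is large enough. Now insert Lemma~\ref{lem:friction}. By \eqref{eq:window}, $(Q_{k+1},V_{k+1})$ is within $R^C/M$ of $(Q_k+\Delta V_k,V_k)$. So the four terms containing $\bar D$ cancel up to $NM^{-3/4}$. What remains is
\[
-\tfrac12N\Delta\nu\,m_3\,\IE[\sigma^2(Q_k)U_k|\cF_k]+o(N\Delta\nu).
\]
By (i) and the continuity of $\sigma^2$, this is the first formula in (iii).

\subsection{The covariance}
Here the required accuracy is $o(\Pi^2\Delta/T)=o(N\Delta)$. By \eqref{eq:Y},
\[
\Pi(Y_{k+1}-Y_k)=\sum_iP_i+O(NL^C).
\]
Apply Proposition~\ref{prop:decouple} to the entries of $(\sum_iP_i)^{\otimes2}$. In the decoupled process the $P_i$ are conditionally independent. By Lemma~\ref{lem:moments}, their sum has conditional second moment
\[
\Delta\,\sigma^2(Q_k)\sum_i|v_i(k\Delta)|^3+O\bigl(NL^C\sqrt\Delta+N^2L^C\bigr).
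\]
Since $N\le\Delta^{1/4}$, the error is $o(N\Delta)$. By the Cauchy--Schwarz inequality, so is the effect of the term $O(NL^C)$ above. Lemma~\ref{lem:speeds} replaces $\sum_i|v_i|^3$ by $Nm_3$, and we obtain the second formula in (iii). This proves Theorem~\ref{thm:tech}, and with it Theorems~\ref{thm:disk} and~\ref{thm:rotor}. \qed

\appendix
\section*{Appendix. Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
The argument is the one-step expansion method of \cite[Chapter~5]{CM}. Primes refer to the next collision.

\emph{Flights.} Fix a label, and let $r,r',y$ be given. The duration $u$ of the flight solves
\[
\bigl|\gamma'(r',Q+uV)-\gamma(r,Q)-u(g\cdot V)n\bigr|=wu .
\]
By the implicit function theorem,
\[
\vp=\Phi_1(r,r',y),\qquad\vp'=\Phi_2(r,r',y),\qquad y'=y+\Phi_3(r,r',y).
\]
These functions are smooth for all $r,r'$, including grazing and unphysical flights. In $C^3$ they are within $O(\ve)$ of their values at $V=0$. There $\Phi_3=0$ and, with $c=\varrho\cos\vp$ and flight length $\tau$,
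\[
\partial_r\Phi_1=-1-\frac c\tau,\quad\partial_{r'}\Phi_1=-\frac{c'}\tau,\quad\partial_r\Phi_2=\frac c\tau,\quad\partial_{r'}\Phi_2=1+\frac{c'}\tau .
\]
For $V\neq0$ we have, more precisely, $\partial_{r'}\Phi_1=-(c'/\tau)(1+O(\ve))$ with a smooth last factor. To see this, differentiate $\gamma'-\gamma=uv^+$ in $r'$ and take the cross product with $v^+-\partial_Q\gamma'\,V$.

\emph{Singularities.} Along a free flight, the signed distance to a nearby obstacle is strictly convex wherever its derivative is small. So the flight meets each lifted obstacle in at most one interval of time, and does not return to the one it leaves. By the finite horizon, only finitely many labels are relevant.

The function $\Phi_1(r,\cdot,y)$ has exactly two critical points, both nondegenerate, as this holds at $V=0$. Let $\vp_\pm(r,y)$ be the critical values. The free flight meets the target exactly when $\vp$ lies between them, and their distance is bounded below. Let $\cS$ consist of the hypersurfaces $\vp=\vp_\pm$, for all labels, and $\vp=\pm\pi/2$. Since the obstacles are disjoint, the one hit first is locally constant off $\cS$. For $|\vp_\pm|\le\pi/2$ we have $\partial_r\vp_\pm=\partial_r\Phi_1\le-1+O(\ve)$. This gives transversality.

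\emph{Invariance.} Differentiating along a standard curve gives
\[
p:=-\frac{\rd r}{\rd r'}=\frac{(c'/\tau)(1+O(\ve))}{1+\xi+c/\tau+O(K_1\ve)},\qquad
\xi'=1+p(1+\xi)+O(K_1\ve),\qquad\dot y'=-p\dot y+O(\ve).
\]
The product $p(1+\xi)$ is bounded independently of $K_0$. Hence the backward contraction of length satisfies
\begin{equation}\label{eq:contract}
\mathfrak q:=\frac{p(1+\xi)}{1+\xi'}\le\min(\vartheta_0,\,C\cos\vp')
\end{equation}
for some $\vartheta_0<1$. The conditions on $\xi$ and $\dot y$ are thus preserved if $K_0$ and $K_1$ are large.

The new slopes are smooth functions of $(r,r',y,\xi,\dot y)$, with
\[
|\partial_\xi\xi'|\le p,\qquad|\partial_{\dot y}\xi'|\le Cp,\qquad|\partial_\xi\dot y'|\le C\ve p,\qquad|\partial_{\dot y}\dot y'|\le(1+C\ve)p .
\]
For large $K_2$, the quantity $\mathfrak k=|\dot\xi|+K_2|\ddot y|$ therefore satisfies $\mathfrak k'\le\vartheta_0^{-1}p^2\mathfrak k+C$. By \eqref{eq:contract}, the bound on $\mathfrak k$ is preserved if $K_3$ is large.

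Cut the image of $W$ at changes of label and at the homogeneity lines. Divide components longer than $\delta_0$ into pieces of length between $\delta_0/2$ and $\delta_0$. On a resulting curve $W'$, the derivatives of $\log p$ and $\log\mathfrak q$ are at most $C/\cos\vp'\le C|W'|^{-2/3}$. It follows that $\mathfrak q\le e^{C\delta_0^{1/3}}|W|/|W'|$, and so
\[
\mathfrak q\,|W|^{-2/3}\le\vartheta_0^{1/3}e^{C\delta_0^{1/3}}|W'|^{-2/3}.
\]
The new density is proportional to $\rho p$. It satisfies the required bound if $K_4$ is large and $\delta_0$ is small.

\emph{Growth.} A short curve crosses at most one of $\vp=\vp_\pm$ for each target, and crosses it once. The points whose free flight meets that target thus form an end segment of $W$. Where two targets are both met, their order is constant. Hence the points of $W$ with a given label form an interval, on which $\vp'$ is monotone.

If $\delta_0$ is small in terms of $k_0$, at most one label has image points in the central strip. Otherwise two nearby flights would each cross two obstacles transversally, in opposite orders, which is impossible for obstacles a fixed distance apart. Each other strip contains a bounded number of components. By \eqref{eq:contract},
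\[
\sum_{\text{components}}\sup\mathfrak q\le\vartheta_0+C\sum_{k\ge k_0}k^{-2}<1
\]
for large $k_0$. The mass of a component $W'$, divided by $|W'|$, is at most $e^{C\delta_0^{1/3}}\sup\mathfrak q/|W|$. Pieces of long components contribute at most $2/\delta_0$ to $\cZ$. Choosing $k_0$, $K_4$ and $\delta_0$ in this order, we obtain $\cZ_1\le\vartheta\cZ_0+C$. Iteration proves the lemma.

Finally, the kicked states in Lemma~\ref{lem:moments} issue from a common source. Their first flight is described by the formulas above with $c=0$ and $\tau\ge1$. So their first collisions form a curve of length at least a constant times $M^{-100}$. On it $\xi=1+c'/\tau+O(\ve)$, $\dot y=O(\ve)$, and the second derivatives are bounded. The density is $\cos\vp$ times a smooth positive factor. Cutting at the homogeneity lines gives at most two standard pairs, with $\cZ\le CM^{100}$.
\end{proof}

\end{document}
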